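\documentclass[final]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{nn}{}[section]

\let\Im\relax
\DeclareMathOperator{\Im}{Im}
\let\Re\relax
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Eell}{\mathcal{E}^{\mathrm{ell}}}

\begin{document}

\title{On Fourier quasicrystals in symmetric spaces\\ and Eisenstein series without a group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
The wave representation and the meromorphic continuation of elliptic Eisenstein series rest on Selberg's pre-trace formula for the orbit of a lattice. We show that this formula does not force periodicity. In every symmetric space of non-compact type we construct Delone sets which satisfy it with a locally finite spectrum, but which contain no lattice orbit and are not contained in finitely many. In the hyperbolic plane we give an explicit example whose non-zero eigenvalues are cuspidal eigenvalues of $\Gamma_1(84)$. Its spectrum is therefore as sparse as that of a compact Riemann surface, in contrast with the Euclidean theorem of Lev and Olevskii. The elliptic Eisenstein series of this set continues meromorphically, has all its poles in the critical strip on the critical line, and satisfies a Kronecker limit formula. Finally, we prove that any set of this kind in the hyperbolic plane is determined by its points in a half-plane.
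\end{abstract}

\section{Introduction}

\begin{nn}\label{int1}
\textbf{Eisenstein series of a point set.}
Let $P$ be a uniformly discrete subset of the hyperbolic plane $\HH$, and let $d$ be the hyperbolic distance. For $\Re(s)>1$ and $z\notin P$, one can form the convergent series
\begin{equation}\label{defseries}
K_{P}(z,s)=\sum_{p\in P}\cosh(d(z,p))^{-s},\qquad
\Eell_{P}(z,s)=\sum_{p\in P}\sinh(d(z,p))^{-s}.
\end{equation}
When $P$ is an orbit of a cofinite Fuchsian group, these are the automorphic kernel and the elliptic Eisenstein series. The latter was introduced by Jorgenson and Kramer, and von Pippich \cite{vP10} established its meromorphic continuation and its Kronecker limit formula. In \cite{JvPS16}, Jorgenson, von Pippich, and Smajlovi\'c obtained both series from a wave distribution, with the aim of carrying the theory to other settings. For a cocompact group, the basic input is Selberg's pre-trace formula \cite{Se56}
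\begin{equation}\label{pretraceintro}
\sum_{p\in P}k(z,p)=\sum_{j\geq0}\widehat{k}(\lambda_j)\Psi_j(z).
\end{equation}
Here $k$ is a point-pair invariant, $\widehat k$ is its Selberg/Harish-Chandra transform, the $\Psi_j$ are bounded eigenfunctions of the Laplacian, and their eigenvalues $\lambda_j$ tend to infinity.

The group does not appear in \eqref{defseries} or in \eqref{pretraceintro}, so it is natural to ask for a converse. \emph{Must a set which satisfies \eqref{pretraceintro} be built from orbits of lattices?}

In $\RR^n$, where \eqref{pretraceintro} becomes the Poisson summation formula, this is the problem of Fourier quasicrystals. Lev and Olevskii \cite{LO15} proved that a uniformly discrete set whose spectrum is also uniformly discrete lies in finitely many translates of a lattice. If the spectrum is only required to be locally finite, then there are aperiodic examples. They were found by Kurasov and Sarnak \cite{KS20} for $n=1$, and by Alon, Kummer, Kurasov, and Vinzant \cite{AKKV25} for all $n$. In symmetric spaces, Bj\"orklund, Hartnick, and Pogorzelski \cite{BHP18}, \cite{BHP21} showed that uniform regular model sets have pure point spherical diffraction. This yields a countable spectrum, which is allowed to accumulate. To continue \eqref{defseries} meromorphically one needs a spectrum without finite accumulation points, and we know of no earlier aperiodic example with this property.
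\end{nn}

\begin{nn}\label{int2}
\textbf{Purpose of this article.}
We answer the question in the negative. We call a Delone set which satisfies \eqref{pretraceintro}, with polynomial bounds, a \emph{Fourier quasicrystal} (Definition \ref{defFQ}). We call a set \emph{totally aperiodic} if any finite list of distances is avoided by its points in arbitrarily large balls (Definition \ref{defTA}). A totally aperiodic Delone set contains no orbit of a cocompact lattice, and it is not contained in a finite union of orbits of discrete groups or of model sets.

\begin{theorem}\label{mainA}
Every Riemannian symmetric space of non-compact type contains uncountably many pairwise non-congruent, totally aperiodic Fourier quasicrystals. They can be chosen so as to contain no orbit of any lattice.
\end{theorem}

In the hyperbolic plane, aperiodicity does not even require a denser spectrum.

\begin{theorem}\label{mainB}
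In the unit disc model of $\HH$, let
\begin{equation}\label{explicit}
P=\left\{\frac{\sqrt{21}\,(a_3+ia_4)}{a_1+i\sqrt7\,a_2}\ :\ a_1,\dots,a_4\in\ZZ,\quad a_1^2+7a_2^2-21a_3^2-21a_4^2=1\right\}.
\end{equation}
\begin{enumerate}
\item[(i)] The set $P$ is a totally aperiodic Fourier quasicrystal.
\item[(ii)] Each non-zero eigenvalue $\lambda_j=1/4+t_j^2$ of $P$ is the eigenvalue of a Maass cusp form for $\Gamma_1(84)$. In particular, $\#\{j:\lambda_j\leq T\}=O(T)$, and $t_j$ is real if $\lambda_j\neq0$.
\item[(iii)] The series $\Eell_P(z,s)$ continues meromorphically to all $s\in\CC$. In $\Re(s)>-1$, all of its poles other than $s=1$ lie on the line $\Re(s)=1/2$.
\item[(iv)] In the upper half-plane model, there are a constant $\rho>0$ and a holomorphic function $H_P$, vanishing simply on $P$ and nowhere else, such that
$$
\Eell_P(z,s)=-2\pi\rho-\log\bigl(|H_P(z)|\Im(z)^{2\pi\rho}\bigr)\cdot s+O(s^2)\qquad\text{as } s\to0 .
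$$
\end{enumerate}
\end{theorem}

Such sets cannot be obtained by modifying a lattice orbit locally. We show in Theorem \ref{unique} that two Fourier quasicrystals in $\HH$ which agree on a half-plane are equal.

The construction runs as follows. We take an irreducible compact quotient $Y$ of $S\times S$, where $S$ is the given symmetric space, on which the exchange of the factors acts. We then intersect the fixed locus of the exchange with a leaf $S\times\{w\}$. The leaf is dense in $Y$, which destroys periodicity. The Laplacian along the leaves is not elliptic on $Y$, so one would not expect a locally finite spectrum. However, on the measure carried by the fixed locus it acts as one half of the full Laplacian of $Y$, and that operator is elliptic.

In \S2 we fix notation and give the definitions. In \S3 we construct the sets and study their geometry, and in \S4 we prove the pre-trace formula and Theorem \ref{mainA}. The example \eqref{explicit} and its spectrum are treated in \S5. In \S6 we derive the wave representation, the continuation, and the limit formula, which completes the proof of Theorem \ref{mainB}. The uniqueness theorem is proved in \S7.
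\end{nn}

\begin{nn}
\textbf{Concluding comments.}
The idea of cutting a dense leaf with a closed transversal is that of \cite{KS20} and \cite{AKKV25}. There the ambient space is a torus, and the Lee--Yang property makes the spectrum locally finite.

The automorphic objects which we use instead are classical. For $S=\HH$ the transversal is a Hirzebruch--Zagier curve \cite{HZ76}. Series attached to such cycles have been continued meromorphically, as automorphic Green's functions of both variables, in \cite{Br99} and \cite{OT03}. The vanishing of periods in \S4 is an archimedean instance of the link between periods and base change, see \cite{HLR86}, and the theta lift in \S5 is the one behind the Doi--Naganuma correspondence, see \cite{Ku78}. The derivation of $\Eell_P$ from $K_P$ in \S6 follows \cite{vP10} and \cite{JvPS16}. What is new, as far as we know, is that the slices of these cycles are totally aperiodic Fourier quasicrystals, together with the uniqueness theorem.

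We do not classify Fourier quasicrystals in $\HH$. In particular, we do not know whether one with a locally finite set of distances must be periodic.
\end{nn}

\section{Background material}

\begin{nn}\label{2.1}
\textbf{Basic notation.}
Let $S$ be a Riemannian symmetric space of non-compact type, with distance $d$, volume $\mu$, and non-negative Laplacian $\Delta$. Let $G$ be the identity component of its isometry group. The function $d^2$ is real-analytic on $S\times S$. If $g\in G$ and $g\neq1$, then the displacement $w\mapsto d(w,gw)$ is unbounded \cite{Wo64}. Hence each of its level sets has measure zero.

A set $P\subset S$ is \emph{uniformly discrete} if the distances between its points are bounded below by a positive number. It is \emph{relatively dense} if $d(z,P)$ is bounded on $S$, and it is a \emph{Delone set} if it has both properties.
\end{nn}

\begin{nn}\label{2.2}
\textbf{Point-pair invariants.}
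By a \emph{test kernel} we mean a smooth function $k$ on $S\times S$ which satisfies $k(gz,gw)=k(z,w)$ for $g\in G$ and vanishes when $d(z,w)$ is large. We put
$$
(L_kf)(z)=\int_Sk(z,p)f(p)\,d\mu(p),\qquad \|k\|_1=\int_S|k(z,p)|\,d\mu(p).
$$
A \emph{joint eigenfunction} is an eigenfunction of all $G$-invariant differential operators on $S$. If $f$ is a joint eigenfunction with character $\chi$, then $L_kf=\widehat k(\chi)f$, where the number $\widehat k(\chi)$ does not depend on $f$; see \cite{Se56}. Suppose that $f$ is bounded and non-zero, with $\Delta f=\lambda f$. Then
\begin{equation}\label{decay}
|\lambda^m\,\widehat k(\chi)|\leq\|\Delta^mk\|_1\qquad(m=0,1,2,\dots).
\end{equation}
For $S=\HH$, the character is determined by $\lambda$, and we write $\widehat k(\lambda)$.
\end{nn}

\begin{nn}\label{2.3}
\textbf{Fourier quasicrystals.}
The following notion is modelled on the pre-trace formula for a cocompact lattice, whose orbits are the basic examples.
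\end{nn}

\begin{definition}\label{defFQ}
A Delone set $P\subset S$ is a \emph{Fourier quasicrystal} if there are non-zero bounded joint eigenfunctions $\Psi_j$, with distinct characters $\chi_j$ and Laplace eigenvalues $\lambda_j\geq0$, such that the following hold.
\begin{enumerate}
\item[(F1)] For some $C>0$ and all $T\geq1$, we have $\sum_{\lambda_j\leq T}\bigl(1+\|\Psi_j\|_\infty\bigr)\ll T^C$.
\item[(F2)] For each test kernel $k$ and each $z\in S$, we have $\sum_{p\in P}k(z,p)=\sum_j\widehat k(\chi_j)\Psi_j(z)$.
\end{enumerate}
\end{definition}

By (F1), only finitely many $\lambda_j$ lie in any bounded interval. By (F1) and \eqref{decay}, the spectral series in (F2) converges absolutely and uniformly. Integration by parts shows in the same way that $\sum_j\Psi_j$ converges as a distribution. By (F2), its sum is the counting measure of $P$.

\begin{lemma}\label{extend}
Let $P\subset\HH$ be a Fourier quasicrystal. Let $k(z,w)=\kappa(d(z,w))$ be smooth, and suppose that for some $\sigma>1$ the function $\kappa(r)$ and all its derivatives are $O(e^{-\sigma r})$. Then \eqref{decay} and \emph{(F2)} hold for $k$.
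\end{lemma}

\begin{proof}
Let $\eta$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $R\geq1$, put $k_R=k\cdot\eta(d-R)$. On radial functions, $\Delta=-\partial_r^2-\coth(r)\partial_r$, so $\|\Delta^m(k-k_R)\|_1\ll_m e^{(1-\sigma)R}$. Apply \eqref{decay} to $k_{R'}$ and to $k_{R'}-k_R$, and let $R'\to\infty$. This gives \eqref{decay} for $k$ and for $k-k_R$. By (F1), the spectral side for $k_R$ therefore tends to that for $k$. The sums over $P$ converge as well, because a disc of radius $r$ contains $O(e^r)$ points of $P$.
\end{proof}

\begin{nn}\label{2.4}
\textbf{Aperiodicity.}
We say that $Q\subset S$ has \emph{finite type} if, for each $r$, only finitely many numbers in $[0,r]$ occur as distances between points of $Q$. An orbit of a discrete group of isometries has finite type. So does the image in $S$ of a model set in $G$.
\end{nn}

\begin{definition}\label{defTA}
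A set $P\subset S$ is \emph{totally aperiodic} if, for each finite set $D\subset(0,\infty)$ and each $R>0$, there is a ball of radius $R$ in which no two points of $P$ have their distance in $D$.
\end{definition}

\begin{lemma}\label{TAcons}
Let $P$ be totally aperiodic, and let $Q_1,\dots,Q_m$ have finite type. Then the set $P\cap(Q_1\cup\dots\cup Q_m)$ is not relatively dense.
\end{lemma}

\begin{proof}
Otherwise there is an $r$ such that each ball of radius $r$ contains $m+1$ points of this set. Two of them lie in the same $Q_i$. Their distance belongs to the finite set $D$ of distances in $(0,2r]$ which occur in one of the $Q_i$. This contradicts Definition \ref{defTA}.
\end{proof}

\begin{nn}\label{2.5}
\textbf{Theta series.}
Let $L$ be a lattice with an integer-valued quadratic form $q$ of signature $(2,2)$. Let $L^\vee$ be its dual for the pairing $q(x+y)-q(x)-q(y)$, and let $N$ be the least positive integer with $Nq(L^\vee)\subset\ZZ$. For a majorant $q_+$ of $q$, a class $\xi\in L^\vee/L$, and $\tau=u+iv\in\HH$, put
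$$
\theta_\xi(\tau,q_+)=v\sum_{x\in L+\xi}\exp\bigl(2\pi iu\,q(x)-2\pi v\,q_+(x)\bigr).
$$
We use Siegel's transformation law in the following form; see \cite{Si51} and \cite[\S4]{Bo98}. For $M\in\mathrm{SL}_2(\ZZ)$, the function $\theta_0(M\tau,q_+)$ is a linear combination of the $\theta_\xi(\tau,q_+)$, with coefficients independent of $\tau$ and $q_+$. Moreover, $\theta_0(M\tau,q_+)=\theta_0(\tau,q_+)$ for $M\in\Gamma_1(N)$.
\end{nn}

\section{The construction of the point sets}

\begin{definition}\label{defadm}
A torsion-free cocompact lattice $\Gamma\subset G\times G$ is \emph{admissible} if it is invariant under the exchange $(\gamma_1,\gamma_2)\mapsto(\gamma_2,\gamma_1)$ and its projections to $G$ are dense. For such a lattice and for $w\in S$, we put
$$
\Lambda=\{h\in G:(h,h^{-1})\in\Gamma\},\qquad P_w=\{hw:h\in\Lambda\},\qquad Y=\Gamma\backslash(S\times S).
$$
\end{definition}

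If $G$ is simple, then a lattice in $G\times G$ which meets both factors trivially is irreducible, and so has dense projections \cite[Corollary 5.21]{Ra72}.

\begin{proposition}\label{exist}
Admissible lattices exist for every $S$.
\end{proposition}

\begin{proof}
A product of admissible lattices for the simple factors of $G$ is admissible, so we may assume that $G$ is simple. Then there are a number field $E$ with at least two archimedean places, one such place $v_0$, and an absolutely simple adjoint group $\mathbf G\subset\mathrm{GL}_n$ over $E$ with the following properties. The identity component of $\mathbf G(E_{v_0})$ is $G$, and $\mathbf G(E_v)$ is compact at all other archimedean places. If the Lie algebra of $G$ is absolutely simple, this is Borel's construction in \cite{Bo63}. If it is complex, take $E=\QQ(\sqrt[3]{2})$ and a rational form of the compact real form.

Choose a positive integer $m$ which is not a square in $E$. Put $F=E(\sqrt m)$, and let $x\mapsto x'$ be the non-trivial automorphism of $F$ over $E$. All archimedean places of $E$ split in $F$. Fix an embedding of $F$ in $E_{v_0}$ over $E$. By the theorems of Borel--Harish-Chandra and Mostow--Tamagawa, the map $\gamma\mapsto(\gamma,\gamma')$ embeds $\mathbf G(\mathcal O_F)$ as a cocompact lattice in $\mathbf G(E_{v_0})^2$; see \cite[Chapter 5]{Mo15}. The image is invariant under the exchange and meets both factors trivially.

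By Selberg's lemma, the image has a torsion-free subgroup of finite index contained in $G\times G$. The intersection of this subgroup with its image under the exchange is admissible.
\end{proof}

From now on, $\Gamma$ is admissible. The set $\Lambda$ is countable and contains $1$. For $(\gamma_1,\gamma_2)\in\Gamma$ and $h\in\Lambda$, we have
$$
(\gamma_1,\gamma_2)(h,h^{-1})(\gamma_2,\gamma_1)^{-1}=\bigl(\gamma_1h\gamma_2^{-1},(\gamma_1h\gamma_2^{-1})^{-1}\bigr).
$$
Therefore
\begin{equation}\label{equiv}
\gamma_1\Lambda\gamma_2^{-1}=\Lambda\qquad\text{and}\qquad P_{\gamma_2w}=\gamma_1P_w .
\end{equation}

\begin{proposition}\label{delone}
For each $w\in S$, the map $h\mapsto hw$ is injective on $\Lambda$, and $P_w$ is a Delone set with constants independent of $w$.
\end{proposition}

\begin{proof}
Since $Y$ is a compact manifold, each non-trivial element of $\Gamma$ moves each point of $S\times S$ by at least some fixed $\ell>0$. Let $h_1\neq h_2$ lie in $\Lambda$. Then $(h_1^{-1}h_2,h_1h_2^{-1})$ is a non-trivial element of $\Gamma$, and it sends $(w,h_2w)$ to $(h_1^{-1}h_2w,h_1w)$. Each coordinate is moved by exactly $d(h_1w,h_2w)$. Hence
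$$
d(h_1w,h_2w)\geq\ell/\sqrt2 .
$$
Next, the sets $U_R=\{(z,w):d(z,hw)<R\text{ for some }h\in\Lambda\}$ are open, and by \eqref{equiv} they are $\Gamma$-invariant. They increase with $R$, and they exhaust $S\times S$ because $1\in\Lambda$. As $Y$ is compact, one of them is all of $S\times S$. This proves relative density.
\end{proof}

In particular, for a compact set $A\subset S$, only finitely many $h\in\Lambda$ satisfy $hA\cap A\neq\emptyset$.

\begin{proposition}\label{aperiodic}
Each $P_w$ is totally aperiodic and contains no orbit of a lattice in $G$. The sets $P_w$ fall into uncountably many congruence classes.
\end{proposition}

\begin{proof}
Fix a finite set $D\subset(0,\infty)$ and a closed ball $B$. For $h_1\neq h_2$, the function $x\mapsto d(h_1x,h_2x)$ is the displacement of $h_1^{-1}h_2\neq1$. By subsection \ref{2.1}, there is a point $x_0$ at which none of these countably many functions takes a value in $D$. Only finitely many $h\in\Lambda$ send a point of the unit ball about $x_0$ into $B$. By continuity, $x_0$ thus has an open neighbourhood $U$ such that, for $x\in U$, no two points of $P_x\cap B$ have their distance in $D$.

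Since the second projection of $\Gamma$ is dense, there is $(\gamma_1,\gamma_2)\in\Gamma$ with $\gamma_2w\in U$. By \eqref{equiv}, no two points of $P_w$ in the ball $\gamma_1^{-1}B$ have their distance in $D$. So $P_w$ is totally aperiodic.

Suppose now that $P_w$ contains an orbit $\Gamma_0p$ of a lattice $\Gamma_0\subset G$. Choose $\gamma_0\in\Gamma_0$ with $r=d(p,\gamma_0p)>0$. Each point of the orbit is then at distance $r$ from another point of $P_w$. Let $Z$ be the set of all $(z,x)\in S\times S$ such that
$$
d(z,h_1x)\leq1\quad\text{and}\quad d(h_1x,h_2x)=r\qquad\text{for some }h_1,h_2\in\Lambda .
$$
This set is closed and $\Gamma$-invariant, and it has measure zero by subsection \ref{2.1}. Given $\varepsilon>0$, choose a continuous function $f\geq0$ on $Y$, equal to $1$ on the image of $Z$, with mean value less than $\varepsilon$. Let $f_0$ be the indicator function of the $1$-neighbourhood of $\Gamma_0p$. Then $f_0\leq f(\cdot,w)$, and hence
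$$
e^{-t\Delta}f_0\leq e^{-t\Delta}f(\cdot,w)\qquad(t>0).
$$
As $t\to\infty$, the left side tends to a positive constant in $L^2(\Gamma_0\backslash S)$, and this constant does not depend on $\varepsilon$. We claim that the right side tends uniformly to the mean value of $f$, which is a contradiction for small $\varepsilon$.

The heat operator contracts the supremum norm, and the common eigenfunctions of the Laplacians in the two variables span a dense subspace of $C(Y)$. It thus suffices to check the claim for such an eigenfunction. If its first eigenvalue is positive, then the limit and the mean value are both zero. If its first eigenvalue is zero, then integration by parts shows that it does not depend on $z$. It is then constant, because the second projection of $\Gamma$ is dense. This proves the claim.

Finally, fix $h\neq1$ in $\Lambda$. The number $d(w,hw)$ is a distance in $P_w$, and it takes uncountably many values as $w$ varies. Each congruence class accounts for only countably many distances.
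\end{proof}

\section{The pre-trace formula}

Let $\Delta_1$ and $\Delta_2$ be the Laplacians in the two variables of $S\times S$. The $G\times G$-invariant differential operators form a commutative algebra, which is closed under adjoints and contains the elliptic operator $\Delta_1+\Delta_2$. Hence $L^2(Y)$ has an orthonormal basis $\{\psi_n\}$ of joint eigenfunctions. We write $\chi^{(n)}$ for the character of $\psi_n$ in the first variable, and $\alpha_n,\beta_n\geq0$ for its eigenvalues under $\Delta_1,\Delta_2$.

The formula
$$
\delta(f)=\sum_{h\in\Lambda}\int_Sf(hw,w)\,d\mu(w),\qquad f\in C_c(S\times S),
$$
defines a Radon measure, which is $\Gamma$-invariant by \eqref{equiv}. It descends to a finite measure on $Y$, again denoted by $\delta$. We define the periods
$$
c_n=\int_Y\overline{\psi_n}\,d\delta .
$$

\begin{lemma}\label{vanish}
If $c_n\neq0$, then $\alpha_n=\beta_n$. Consequently, for some $C>0$ and all $T\geq1$, we have
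\begin{equation}\label{polybound}
\sum_{c_n\neq0,\ \alpha_n\leq T}\bigl(1+|c_n|\,\|\psi_n\|_\infty\bigr)\ll T^C .
\end{equation}
\end{lemma}

\begin{proof}
Let $f_1,f_2\in C_c^\infty(S)$ and $h\in\Lambda$. Since $\Delta$ is symmetric and commutes with $h$, we have
$$
\int_S(\Delta f_1)(hw)f_2(w)\,d\mu(w)=\int_Sf_1(hw)(\Delta f_2)(w)\,d\mu(w).
$$
A distribution on $S\times S$ is determined by its values on products $f_1\otimes f_2$. Summing over $h$, we get $\Delta_1\delta=\Delta_2\delta$ on $S\times S$, and hence on $Y$. Pairing with $\overline{\psi_n}$ gives $(\alpha_n-\beta_n)c_n=0$.

It follows that each $\psi_n$ occurring in \eqref{polybound} has eigenvalue at most $2T$ for the Laplacian $\Delta_1+\Delta_2$ of the compact manifold $Y$. By Weyl's law and the Sobolev inequality, the number of these functions and their supremum norms are bounded by a power of $T$. Finally, $|c_n|\leq\delta(Y)\|\psi_n\|_\infty$.
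\end{proof}

\begin{theorem}\label{pretrace}
For each test kernel $k$ and all $z,w\in S$, we have
\begin{equation}\label{ptf}
\sum_{p\in P_w}k(z,p)=\sum_{c_n\neq0}\widehat k(\chi^{(n)})\,c_n\psi_n(z,w),
\end{equation}
with absolute and uniform convergence. Each $P_w$ is a Fourier quasicrystal, and its component of eigenvalue $0$ is the constant $\rho=\delta(Y)/\vol(Y)>0$.
\end{theorem}

\begin{proof}
The convergence follows from \eqref{decay} and \eqref{polybound}. We have $\delta=\sum_nc_n\psi_n$ as distributions on $Y$, and therefore also on $S\times S$. Fix $z\in S$ and $\varphi\in C_c^\infty(S)$, and apply this identity to the test function $(p,w)\mapsto k(z,p)\varphi(w)$. By subsection \ref{2.2}, the result is
$$
\int_S\varphi(w)\sum_{h\in\Lambda}k(z,hw)\,d\mu(w)=\sum_{c_n\neq0}\widehat k(\chi^{(n)})\,c_n\int_S\varphi(w)\psi_n(z,w)\,d\mu(w).
$$
By Proposition \ref{delone}, the inner sum on the left is the left side of \eqref{ptf}. Both sides of \eqref{ptf} are continuous in $w$ and $\varphi$ is arbitrary, so \eqref{ptf} holds everywhere.

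Now fix $w$. For each character $\chi$, form the finite sum of the functions $c_n\psi_n(\cdot,w)$ with $c_n\neq0$ and $\chi^{(n)}=\chi$. Let the $\Psi_j$ be those sums which do not vanish identically. Then (F1) follows from \eqref{polybound}, and (F2) is \eqref{ptf}. If $c_n\neq0$ and $\alpha_n=0$, then $\beta_n=0$, so $\psi_n$ is constant and $c_n\psi_n=\rho$.
\end{proof}

Theorem \ref{mainA} follows from Propositions \ref{exist} and \ref{aperiodic} and Theorem \ref{pretrace}.

\begin{remark}
The density of the projections was used only in Proposition \ref{aperiodic}. If one takes instead $\Gamma=\Gamma_0\times\Gamma_0$, then $\Lambda=\Gamma_0$, and \eqref{ptf} is Selberg's formula for $\Gamma_0\backslash S$. Lattice orbits and our sets are thus the reducible and the irreducible cases of one construction.
\end{remark}

\section{An explicit example and its spectrum}

In this section we use the disc model, so that $G=\mathrm{SU}(1,1)/\{\pm1\}$. Let
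$$
\mathcal O=\left\{\begin{pmatrix}a&\sqrt3\,b\\ \sqrt3\,\overline b&\overline a\end{pmatrix}:\ a,b\in\ZZ[\sqrt7,i]\right\}.
$$
This is an order in the quaternion algebra $(-1,3)$ over $F=\QQ(\sqrt7)$, with the determinant as reduced norm. We write $x^*$ for the adjugate of $x$. We write $x\mapsto x'$ for the automorphism of $\mathcal O$ which changes the sign of $\sqrt7$ and fixes $i$ and $\sqrt3$. Put
$$
\widetilde\Gamma=\{\gamma\in1+\sqrt7\,\mathcal O:\det\gamma=1\},\qquad L=\{x\in\mathcal O:x'=x^*\},
$$
and let $\Gamma$ be the image of $\widetilde\Gamma$ in $G\times G$ under $\gamma\mapsto(\gamma,\gamma')$.

The elements of $L$ are those with $a=a_1-i\sqrt7\,a_2$ and $b=\sqrt7\,(a_3+ia_4)$, where $a_1,\dots,a_4\in\ZZ$. On $L$, the determinant is the form
$$
q=a_1^2+7a_2^2-21a_3^2-21a_4^2 ,
$$
which has signature $(2,2)$ and level $N=84$.

\begin{lemma}\label{example}
The lattice $\Gamma$ is admissible, $\Lambda=\{x\in L:q(x)=1\}/\{\pm1\}$, and $P_0$ is the set \eqref{explicit}.
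\end{lemma}

\begin{proof}
The norm form $x_1^2+x_2^2-3x_3^2-3x_4^2$ is anisotropic over $\QQ_3$. The field $F$ embeds in $\QQ_3$, because $7\equiv1\pmod3$. So the algebra is a division algebra, and it is split at both real places of $F$. Hence its units of norm one in $\mathcal O$ form a cocompact lattice in $\mathrm{SU}(1,1)^2$, and so does the finite index subgroup $\widetilde\Gamma$.

Let $\gamma=1+\sqrt7\,x\in\widetilde\Gamma$. The equation $\det\gamma=1$ gives $\tr\gamma-2=-7\det x\in7\,\ZZ[\sqrt7]$. If $\gamma$ has finite order, then both conjugates of $\tr\gamma-2$ have absolute value at most $4$. Its norm is then less than $49$ in absolute value, which forces $\tr\gamma=2$ and $\gamma=1$. Thus $\widetilde\Gamma$ is torsion-free and does not contain $-1$. It follows that $\Gamma$ is torsion-free and meets both factors trivially. It is invariant under the exchange, since $\widetilde\Gamma'=\widetilde\Gamma$. So $\Gamma$ is admissible.

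The set $\Lambda$ is the image of $\{\gamma\in\widetilde\Gamma:\gamma'=\gamma^{-1}\}=\widetilde\Gamma\cap L$. If $x\in L$ and $q(x)=1$, then $a_1\equiv\pm1\pmod 7$ and $x\equiv a_1\pmod{\sqrt7\,\mathcal O}$. Hence exactly one of $\pm x$ lies in $\widetilde\Gamma$. Finally, $x$ sends $0$ to $\sqrt3\,b/\overline a$, which is the point in \eqref{explicit}.
\end{proof}

\begin{proposition}\label{theta}
For this lattice $\Gamma$, suppose that $c_n\neq0$ and $\alpha_n\neq0$. Then $\alpha_n$ is the eigenvalue of a non-zero Maass cusp form of weight $0$ for $\Gamma_1(84)$.
\end{proposition}

\begin{proof}
For $z=g_1\cdot0$ and $w=g_2\cdot0$ with $g_1,g_2\in\mathrm{SU}(1,1)$, let $q_{z,w}(x)$ be one half of the squared Hilbert--Schmidt norm of $g_1^{-1}xg_2$. This is a majorant of $q$ on $L\otimes\RR$, and
\begin{equation}\label{majorant}
q_{z,w}(x)=q(x)\cosh(d(z,xw))\qquad\text{if }q(x)>0 .
\end{equation}
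For $\gamma\in\widetilde\Gamma$, the map $x\mapsto\gamma x\gamma'^{-1}$ preserves $L$ and $q$. Hence $\theta(\tau;z,w)=\theta_0(\tau,q_{z,w})$ is a smooth function of $(z,w)\in Y$. By subsection \ref{2.5}, the function
$$
f(\tau)=\int_Y\theta(\tau;z,w)\,\overline{\psi_n(z,w)}\,d\mu(z)\,d\mu(w)
$$
is invariant under $\Gamma_1(84)$. We verify three properties of $f$.

\emph{It is an eigenfunction.} As a function of $z$, the majorant $q_+=q_{z,w}(x)$ satisfies
$$
\Delta_1q_+=-2q_+,\qquad|\nabla_zq_+|^2=q_+^2-q(x)^2 .
$$
For $q(x)>0$ this follows from \eqref{majorant}. Both identities are polynomial in $x$, so they hold for all $x$. Using them, one finds that $\Delta_1$ and $\Delta_\tau=-v^2(\partial_u^2+\partial_v^2)$ multiply the term $v\exp(2\pi iuq-2\pi vq_+)$ by the same factor, namely
$$
4\pi vq_+-4\pi^2v^2(q_+^2-q^2).
$$
Hence $\Delta_\tau\theta=\Delta_1\theta$, and so $\Delta_\tau f=\alpha_nf$.

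\emph{It is cuspidal.} On a relatively compact fundamental domain for $\Gamma$, the forms $q_{z,w}$ are uniformly positive definite. Let $M\in\mathrm{SL}_2(\ZZ)$. By subsection \ref{2.5}, on this domain we have $\theta(M\tau;z,w)=A_Mv+O(e^{-\varepsilon v})$ as $v\to\infty$, where $\varepsilon>0$ and $A_M$ is a constant. Since $\psi_n$ is orthogonal to the constants, $f(M\tau)=O(e^{-\varepsilon v})$.

\emph{It is non-zero.} By Lemma \ref{example} and \eqref{majorant}, we have
$$
\int_0^1\theta(\tau;z,w)e^{-2\pi iu}\,du=2v\sum_{p\in P_w}e^{-2\pi v\cosh(d(z,p))} .
$$
The transform of the kernel $e^{-2\pi v\cosh d}$ at $1/4+t^2$ is
$$
\int_0^\infty\!\!\int_{-\infty}^\infty e^{-\pi v(x^2+y^2+1)/y}\,y^{1/2+it}\,\frac{dx\,dy}{y^2}=2v^{-1/2}K_{it}(2\pi v),
$$
where $K_{it}$ is the Bessel function. By Lemma \ref{extend}, formula \eqref{ptf} applies to this kernel. Writing $\alpha_n=1/4+t^2$, we conclude that the first Fourier coefficient of $f$ is $4c_n\sqrt v\,K_{it}(2\pi v)$. This is not identically zero.
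\end{proof}

Part (i) of Theorem \ref{mainB} follows from Lemma \ref{example}, Proposition \ref{aperiodic}, and Theorem \ref{pretrace}. Part (ii) follows from Proposition \ref{theta} and two known facts. First, a cofinite Fuchsian group has $O(T)$ cuspidal eigenvalues up to $T$; see \cite[Chapter 11]{Iwa02}. Second, Booker, Lee, and Str\"ombergsson \cite{BLS20} proved that every cuspidal eigenvalue of $\Gamma_1(N)$ is at least $1/4$ for $N\leq880$.

\section{The wave representation of elliptic Eisenstein series}

We return to the upper half-plane. Let $P=P_w\subset\HH$, for any admissible lattice and any $w$. We order the eigenvalues as $0=\lambda_0<\lambda_1<\cdots$, so that $\Psi_0=\rho$. We write $\lambda_j=1/4+t_j^2$, with $t_j\geq0$ or $t_j\in(0,i/2]$. There are infinitely many eigenvalues, because the counting measure of $P$ is not a smooth function.

\begin{definition}
Following \cite{JvPS16}, we define the \emph{wave distribution} of $P$ by
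$$
\mathcal W_P(z)(g)=\sum_{j\geq0}H(t_j,g)\Psi_j(z),\qquad H(t,g)=2\int_0^\infty\cos(tu)g(u)\,du,
$$
for those functions $g$ for which the integrals and the series converge absolutely.
\end{definition}

For $\Re(s)>1$, it is shown in \cite[\S4]{JvPS16} that the Selberg/Harish-Chandra transform of $\cosh(d)^{-s}$ at $1/4+t^2$ equals
\begin{equation}\label{hs}
H(t,g_s)=h_s(t):=\frac{2^{s-1}\sqrt\pi}{\Gamma(s)}\,\Gamma\Bigl(\frac{s-\frac12-it}{2}\Bigr)\Gamma\Bigl(\frac{s-\frac12+it}{2}\Bigr),
\end{equation}
where $g_s(u)=\sqrt{2\pi}\,\Gamma(s-\frac12)\Gamma(s)^{-1}\cosh(u)^{1/2-s}$. By the duplication formula, $h_s(i/2)=2\pi/(s-1)$.

\begin{proposition}\label{waveK}
For $\Re(s)>1$ and $z\in\HH$, we have
\begin{equation}\label{Kexp}
K_P(z,s)=\mathcal W_P(z)(g_s)=\frac{2\pi\rho}{s-1}+\sum_{j\geq1}h_s(t_j)\Psi_j(z).
\end{equation}
The right side is meromorphic on $\CC$. Away from the poles of its terms, it converges uniformly in $z$ and locally uniformly in $s$.
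\end{proposition}

\begin{proof}
The identity follows from Lemma \ref{extend} and \eqref{hs}. For $s$ in a compact set and large real $t$, Stirling's formula gives $h_s(t)\ll t^{\Re(s)-3/2}e^{-\pi t/2}$. The remaining assertions now follow from (F1).
\end{proof}

\begin{theorem}\label{cont}
For $z\notin P$, the series $\Eell_P(z,s)$ continues meromorphically to $\CC$. In $\Re(s)>-1$, it has a simple pole of residue $2\pi\rho$ at $s=1$, and its other poles are among the points $1/2\pm it_j$ with $j\geq1$. If $t_j>0$, then the residue at $s_j=1/2+it_j$ is
$$
2^{s_j}\sqrt\pi\,\frac{\Gamma(it_j)}{\Gamma(s_j)}\,\Psi_j(z).
$$
\end{theorem}

\begin{proof}
For $\Re(s)>1$, the binomial series for $(1-\cosh(d)^{-2})^{-s/2}$ gives
\begin{equation}\label{binom}
\Eell_P(z,s)=\sum_{m=0}^\infty\frac{(s/2)_m}{m!}K_P(z,s+2m),
\end{equation}
where $(\cdot)_m$ is the Pochhammer symbol. Let $s$ range over a compact subset of $\CC$ and $z$ over a compact subset of $\HH\setminus P$. The coefficients then grow at most polynomially in $m$. For large $m$, the defining series gives $K_P(z,s+2m)\ll\cosh(d(z,P))^{-2m}$. So the tail of \eqref{binom} converges uniformly, and the finitely many other terms are meromorphic by Proposition \ref{waveK}.

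The terms with $m\geq1$ are holomorphic in $\Re(s)>-1$. The poles and residues in this half-plane can therefore be read off from \eqref{hs} and \eqref{Kexp}.
\end{proof}

Each $\Psi_j$ is real-analytic and non-zero. Hence, for almost every $z$, all the points $s_j$ with $t_j>0$ are indeed poles.

\begin{theorem}\label{kronecker}
There is a holomorphic function $H_P$ on $\HH$, vanishing simply on $P$ and nowhere else, such that for $z\notin P$ we have
$$
\Eell_P(z,s)=-2\pi\rho-\log\bigl(|H_P(z)|\Im(z)^{2\pi\rho}\bigr)\cdot s+O(s^2)\qquad\text{as }s\to0 .
$$
Moreover, $|H_P(z)|\Im(z)^{2\pi\rho}\asymp d(z,P)$ uniformly on $\HH$.
\end{theorem}

\begin{proof}
For $j\geq1$, the two gamma factors in the numerator of \eqref{hs} are finite at $s=0$, so $h_0(t_j)=0$. By Proposition \ref{waveK}, we thus have $K_P(z,s)=-2\pi\rho+b(z)s+O(s^2)$ with a bounded continuous function $b$. For $m\geq1$, we have $(s/2)_m/m!=s/(2m)+O(s^2)$. Since \eqref{binom} may be differentiated term by term, we get $\Eell_P(z,s)=-2\pi\rho+e_1(z)s+O(s^2)$, where
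\begin{equation}\label{e1}
e_1(z)=b(z)+\sum_{m\geq1}\frac{K_P(z,2m)}{2m}=b(z)-\sum_{p\in P}\log\tanh(d(z,p)).
\end{equation}
This function is real, because $\Eell_P(z,s)$ is real for real $s$. As $P$ is a Delone set, \eqref{e1} shows that $e_1(z)+\log d(z,P)$ is bounded.

For $\Re(s)>1$, termwise differentiation on $\HH\setminus P$ yields
$$
\bigl(\Delta-s(1-s)\bigr)\Eell_P(z,s)=-s^2\,\Eell_P(z,s+2).
$$
The continuation is locally uniform in $z$, so this identity persists near $s=0$ in the sense of distributions. Comparing the coefficients of $s$, we find $\Delta e_1=-2\pi\rho$. Since $\Delta\log\Im(z)=1$, the function $\phi=-e_1-2\pi\rho\log\Im(z)$ is harmonic on $\HH\setminus P$. Furthermore, $\phi-\log|z-p|$ is bounded near each $p\in P$.

By Weierstrass' theorem, there is a holomorphic function $H_0$ on $\HH$ which vanishes simply on $P$ and nowhere else. Then $\phi-\log|H_0|$ extends to a harmonic function on $\HH$, and so it is the real part of a holomorphic function $H_1$. The function $H_P=H_0e^{H_1}$ has all the asserted properties.
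\end{proof}

Parts (iii) and (iv) of Theorem \ref{mainB} follow from part (ii) and Theorems \ref{cont} and \ref{kronecker}.

\section{A uniqueness theorem}

We now consider arbitrary Fourier quasicrystals in $\HH$. By a half-plane we mean an open region bounded by a geodesic.

\begin{lemma}\label{harm}
Let $0=\lambda_0<\lambda_1<\cdots$, and let $\Phi_j$ be bounded functions on $\HH$, possibly zero, which satisfy $\Delta\Phi_j=\lambda_j\Phi_j$ and the bound \emph{(F1)}. If the distribution $f=\sum_j\Phi_j$ is harmonic on a half-plane, then $f=\Phi_0$ on that half-plane.
\end{lemma}

\begin{proof}
We may assume that the half-plane is $\{x+iy:x>0\}$. The distance $r(z)$ from $z=x+iy$ to its boundary satisfies $\sinh r(z)=x/y$.

Fix a test kernel $k\geq0$ supported in $d\leq1$, with $\|k\|_1=1$. Then $\widehat k(0)=1$, and $\widehat k(\lambda)$ decays rapidly as $\lambda\to\infty$. Choose $J$ such that $|\widehat k(\lambda_j)|\leq e^{-2}$ for $j>J$, and put $A(\lambda)=\prod_{j=1}^J(1-\lambda/\lambda_j)$. For $m\geq1$, we have
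$$
A(\Delta)L_k^mf=\Phi_0+\sum_{j>J}A(\lambda_j)\,\widehat k(\lambda_j)^m\,\Phi_j=\Phi_0+O(e^{-2m}).
$$
The implied constant is independent of $m$ and $z$, because $\sum_j|A(\lambda_j)\widehat k(\lambda_j)|\,\|\Phi_j\|_\infty$ is finite.

At a point $z$ of the half-plane with $r(z)>m$, the left side equals $f(z)$, by the mean value property. Hence $f-\Phi_0=O(e^{-2r(z)})$ for $r(z)>1$. In particular, the harmonic function $f-\Phi_0$ is $O(y^2)$ as $y\to0$, uniformly for $1<x<2$. By Schwarz reflection it extends harmonically across the interval $(1,2)$, where it vanishes together with its normal derivative. It is therefore zero throughout the half-plane.
\end{proof}

\begin{theorem}\label{unique}
Two Fourier quasicrystals in $\HH$ which agree on a half-plane are equal.
\end{theorem}

\begin{proof}
Let $\nu$ be the difference of their counting measures. Subtracting the two expansions, we can write $\nu=\sum_j\Phi_j$ as in Lemma \ref{harm}. Since $\nu$ vanishes on the half-plane, so does $\Phi_0$. Being harmonic, $\Phi_0$ then vanishes on all of $\HH$.

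It follows that the distribution $f=\sum_{j\geq1}\lambda_j^{-1}\Phi_j$ satisfies $\Delta f=\nu$. So $f$ is harmonic outside the support of $\nu$, and by Lemma \ref{harm} it vanishes on the half-plane. The support of $\nu$ is discrete, so its complement is connected, and $f$ vanishes on the whole complement. On the other hand, near a point $p$ of the support, $f$ differs from $\pm\frac1{2\pi}\log|z-p|$ by a harmonic function. Hence there is no such point, and $\nu=0$.
\end{proof}

\end{document}
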